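# Periodic solutions of completely resonant nonlinear wave equations for a full interval of frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We study the equation $u_{tt}-u_{xx}=\varphi(u)$ with Dirichlet boundary conditions, where $\varphi(u)=\Phi u^3+O(u^5)$, $\Phi\neq0$, is odd, of class $C^3$ and of at most exponential growth. Small periodic solutions are known to exist, for smooth $\varphi$, when the frequency lies in a Cantor set of asymptotically full measure. We remove the Cantor set: every number in a one-sided neighbourhood of $1$ is the frequency of a small weak solution with the same leading term. As a consequence, the cubic wave and Klein–Gordon equations have infinitely many weak periodic solutions of every period. The proof splits the resonant Fourier modes into a lacunary family of Duffing oscillators, coupled mainly through a mass counterterm, and removes the counterterm by a degree argument.*

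## 1. Introduction

We look for time-periodic solutions of
$$u_{tt}-u_{xx}=\varphi(u),\qquad u(0,t)=u(\pi,t)=0,\tag{1.1}$$
where $\varphi\in C^3(\mathbb R)$ is odd and, for some $\Phi\ne0$ and $c_0>0$,
$$\varphi'(0)=0,\qquad |\varphi'''(y)-6\Phi|\le c_0\,y^2e^{c_0|y|}.\tag{1.2}$$
Examples are $\sin u-u$, $\sinh u-u$ and all odd polynomials starting with a cubic term. The linear frequencies are the integers, so the problem is completely resonant.

Periods which are rational multiples of $\pi$ can be treated variationally, as was shown by Rabinowitz [19] and by Brezis, Coron and Nirenberg [9]; see the survey [8]. For other periods small divisors appear, and the known results impose arithmetic conditions. This is already so for the equation with a mass, studied by Craig and Wayne [10]. In the resonant case the first results [17], [3], [4] covered a set of frequencies of measure zero. Gentile, Mastropietro and Procesi [16] obtained, for odd analytic $\varphi=\Phi u^3+O(u^5)$, a Cantor set of frequencies of density one at $1$. Berti and Bolle [5], [6], [7] and Baldi and Berti [2] extended this to other nonlinearities and to finite smoothness, and Silimbani [20] to an equation on $\mathbb S^3$.

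All these sets omit a dense set of frequencies. Apart from the variational results, what is known there concerns special rational frequencies [1], [13], [15]. From numerical work and an analysis of few-mode systems, Ficek and Maliborski [14] suggested that for $\varphi=\pm u^3$ solutions exist for every frequency, possibly with large amplitude. We prove that near the linear frequencies all the gaps are filled by small weak solutions.

Set $\sigma=\operatorname{sgn}\Phi$ and $\omega_\varepsilon=\sqrt{1-\sigma\varepsilon}$. As in [3], [16], let $a_0$ be the odd solution of minimal period $2\pi$, with $\dot a_0(0)>0$, of
$$\ddot a_0+3\langle a_0^2\rangle a_0+a_0^3=0\tag{1.3}$$
(see Appendix A1), and put $u_0(x,t)=a_0(t+x)-a_0(t-x)$. Here $\langle\cdot\rangle$ is the average over all periodic variables, and $\|u\|_p=\langle|u|^p\rangle^{1/p}$.

By a *solution* we mean a function $u$, odd and $2\pi$-periodic in $x$, such that $e^{c|u|}$ is locally integrable for every $c$ and the equation holds in distributions. By d'Alembert's formula, $u$ is a continuous function plus a free wave with profile in every $L^p$. So $t\mapsto u(\cdot,t)$ is continuous in $L^p$, and the boundary conditions hold as $L^p$ traces.

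**Theorem.** *Assume (1.2). There is $\varepsilon_0>0$ such that, for every $q\in\mathbb N$ and **every** $\varepsilon\in(0,\varepsilon_0/q^2]$, equation (1.1) has a solution $u_{\varepsilon,q}$ of minimal period $2\pi/(q\omega_\varepsilon)$ with*
$$\big\|u_{\varepsilon,q}(x,t)-q\sqrt{\varepsilon/|\Phi|}\;u_0(qx,q\omega_\varepsilon t)\big\|_p\le C_p\,(q^2\varepsilon)^{5/6}\qquad\text{for all }p<\infty.\tag{1.4}$$
*The constants $C_p$ depend only on $p$ and $\varphi$. If $\omega_\varepsilon$ is rational, the solution is continuous.*

**Corollary.** *Let $m_0\in\mathbb R$ and $\Phi\neq0$, and consider $u_{tt}-u_{xx}+m_0u=\Phi u^3$ with Dirichlet conditions. Every sufficiently small $T>0$ is the minimal period of a solution with $c/T\le\|u\|_2\le C/T$. Hence for **every** $T>0$ there is an unbounded sequence of non-stationary $T$-periodic solutions.*

The Theorem replaces the Cantor set of [16] by the whole interval, and needs only three derivatives of $\varphi$. For $m_0=0$, rescaling the known Cantor families already gives almost every period. To our knowledge the Corollary is the first result for all periods, Liouville multiples of $\pi$ included.

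The price is regularity. On their Cantor set the solutions of [16] are analytic, with error $O(\varepsilon^{3/2})$. We do not prove that ours are bounded, or of finite energy, when the frequency is irrational. For this reason (1.2) is required on all of $\mathbb R$.

We first take $q=1$. Rescaling $u$ by $\sqrt{\varepsilon/|\Phi|}$ and time by $\omega=\omega_\varepsilon$ gives an equation on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$:
$$\Lambda u=g(u),\qquad \Lambda=\frac{\omega^2\partial_t^2-\partial_x^2}{1-\omega^2},\qquad g(y)=y^3+\varepsilon f(y).\tag{1.5}$$
In Sections 2 to 6 we use only that $\varepsilon$ is small, $\omega>0$, and
$$0<|1-\omega^2|\le\varepsilon,\qquad f\in C^3\text{ is odd},\qquad |f^{(i)}(y)|\le C_0e^{|y|}\quad(0\le i\le3).\tag{1.6}$$
The other cases are deduced in Section 7.

The small eigenvalues of $\Lambda$ lie on a lacunary family of lines in the frequency lattice. We replace the average $\langle g'(u)\rangle$ by a parameter $M$. The equation on each line is then close to a Duffing equation. When $M$ crosses an eigenvalue, two new solutions appear, but the total degree of the small solutions stays odd, so no parameter has to be excluded.

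To solve the remaining scalar equation we increase $M$. When a pair of solutions grows beyond a threshold, we discard it if the degree allows, and otherwise follow one of its members. All followed branches contribute to the scalar equation with the same sign. So their amplitudes are square summable, and this gives compactness.

Several ingredients come from elsewhere. Counterterms which are fixed at the end are used in [16]. The subtraction of the mean is Wick ordering, whose effect on weak limits is known for the Schrödinger equation [18]. The secondary branches are described for few-mode systems in [14]. Frequency envelopes are taken from [21]. The final step is modelled on Erdős' proof that the rational points of $\ell^2$ have no bounded non-empty clopen subset [12].

## 2. Lyapunov–Schmidt decomposition

For $\nu=(n,m)\in\mathbb Z^2$, the operator $\Lambda$ multiplies $e^{i(nt+mx)}$ by $\lambda(\nu)=(m^2-\omega^2n^2)/(1-\omega^2)$. Set
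$$X(\nu)=\frac{m+\omega n}{|1-\omega^2|^{1/2}},\qquad Y(\nu)=\frac{m-\omega n}{|1-\omega^2|^{1/2}},\qquad \Delta=\frac{2\omega}{|1-\omega^2|}\ge\frac1\varepsilon .$$
Then
$$|\lambda|=|XY|,\qquad X(\nu)Y(\nu')-X(\nu')Y(\nu)=\Delta\det(\nu,\nu').\tag{2.1}$$
We use the classical relative minima of this lattice.

**Definition 1.** *Order the pairs $(|X(\nu)|,|Y(\nu)|)$, $\nu\ne0$, componentwise. Let $(X_j,Y_j)$ be the minimal pairs, numbered by an interval $\mathcal J\subset\mathbb Z$ so that $X_j$ increases and $Y_j$ decreases. Let $\nu_j$ be a vector giving the $j$-th pair, and set*
$$\lambda_j=\lambda(\nu_j),\qquad D_j=\Delta/|\lambda_j|\in(0,\infty],\qquad S_j=\{l\nu_j:\ l\in\mathbb Z,\ 0<|l|\le D_j/8\}.$$
*We call $S_j$ the $j$-th line, and write $W$ for the set of non-zero vectors on no line. For $\nu\neq0$ put*
$$J(\nu)=\{j:\ X_j\le|X(\nu)|,\ Y_j\le|Y(\nu)|\}.$$

The $\nu_j$ are primitive and pairwise non-parallel, and $J(\nu)$ is a non-empty finite interval. Below, $I$ and $J$ denote finite intervals of $\mathcal J$, and $|J|$ is the cardinality. We write $u_J$ for the part of $u$ with frequencies in $\{\nu:J(\nu)=J\}$.

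The reflection $m\to-m$ exchanges $|X|$ and $|Y|$. We take for $\nu_0$ the vector, $(1,0)$ or $(0,1)$, which minimizes $X^2+Y^2$. Then $S_0=\emptyset$ and $\mathcal J=-\mathcal J$. For $j\ge1$ we take $\nu_{-j}$ to be the reflection of $\nu_j$. Positive indices correspond to $nm>0$, so we can take $\nu_1=(1,1)$, with $\lambda_1=1$.

Choose increasing finite sets $\Omega_N\supset S_1$ which exhaust $\mathbb Z^2\setminus\{0\}$ and are invariant under the sign changes of $n$ and $m$. We require that each finite $S_j$ be contained in $\Omega_N$ or disjoint from it. Let $\mathcal H_N$ be the space of real functions with frequencies in $\Omega_N$ which are even in $t$ and odd in $x$. Let $P$ and $Q_j$ be the projections on $W\cap\Omega_N$ and $S_j\cap\Omega_N$. For $u\in\mathcal H_N$ we write
$$u=w+\sum_j\eta_j,\qquad w=Pu,\quad \eta_j=Q_ju.$$
We regard $\eta_j$ as an odd function of $\xi=\nu_j\cdot(t,x)$; as such, $\eta_{-j}=-\eta_j$.

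Define the renormalized nonlinearities
$$\mathcal N_g(u)=g(u)-\langle g'(u)\rangle u=\mathcal N_0(u)+\varepsilon\mathcal N_f(u),\qquad \mathcal N_0(u)=u^3-3\langle u^2\rangle u.$$
Given couplings $\theta_W$ and $\theta_j=\theta_{-j}$ in $[0,1]$, put $\theta u=\theta_Ww+\sum\theta_j\eta_j$. For $M\in[\frac12,2]$, the *system of level $N$* is
$$\begin{aligned}\text{P}\qquad&(\Lambda-M)w=\theta_W\,P\,\mathcal N_g(\theta u),\\ \text{Q}_j\qquad&(\Lambda-M)\eta_j=Q_j\big[\theta_j\,\mathcal N_g(\theta u)+(1-\theta_j^4)\,\mathcal N_0(\eta_j)\big].\end{aligned}\tag{2.2}$$
The *counterterm* of a solution is
$$s=M-\langle g'(\theta u)\rangle.$$
If all couplings equal $1$ and $s=0$, then (2.2) is the Galerkin truncation of (1.5).

**Definition 2.** *Let $\alpha=1/50$. An envelope is a positive even sequence $(\beta_j)_{j\in\mathcal J}$ with $\beta_{j\pm1}\le2^\alpha\beta_j$ and $\sum\beta_j^2\le B$. We write $\beta_J=\max_{j\in J}\beta_j$.*

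Here $B$ is an absolute constant, fixed in Section 6. The constants $C$, $c$ and those in $O(\cdot)$ depend only on $B$ and $C_0$, and $\varepsilon$ is small in terms of these. We consider solutions of (2.2) such that, for some envelope,
$$\|\eta_j\|_\infty\le\beta_j,\qquad \|w_J\|_\infty\le2^{-|J|/8}\beta_J,\qquad \mu_j:=M-3\langle\eta_j^2\rangle\ge\tfrac14 .\tag{2.3}$$

**Definition 3.** *An approximating sequence is a sequence of solutions $u^{(n)}$ of (2.2), of levels $N_n\to\infty$, with these properties:*

* *each has $s=0$;*
* *all satisfy (2.3) with the same envelope;*
* *all couplings of $u^{(n)}$ equal $1$, except possibly $\theta_{\pm i_n}$, where $i_n\to\infty$.*

The proof consists of two steps. The first occupies Sections 3 to 5, and the second Section 6.

**Proposition 1.** *Every approximating sequence has a subsequence converging in every $L^p$, $p<\infty$, to a solution of (1.5). The convergence is uniform if $\omega$ is rational.*

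**Proposition 2.** *If (1.6) holds and $\varepsilon\le\varepsilon_0(C_0)$, there is an approximating sequence with $\|u^{(n)}-u_0\|_p\le C_p\,\varepsilon^{1/3}$ for all $p<\infty$.*

## 3. Multiscale decomposition: the frequency lattice

**Lemma 1.** *(i) One has $\Delta/2\le X_{j+1}Y_j\le\Delta$, $X_{j+2}\ge2X_j$ and $Y_j\ge2Y_{j+2}$. In particular*
$$X_bY_a\ge c\,2^{(b-a)/2}\Delta\qquad(a<b).\tag{3.1}$$
*The set $\mathcal J$ is finite exactly when $\omega$ is rational. In that case the last $Y_j$ and the first $X_j$ vanish.*

*(ii) If $\nu\in S_j$, then $J(\nu)=\{j\}$.*

*(iii) Let $\nu\ne0$ be a sum of at most $p$ vectors $\nu'$ with $J(\nu')\subset[a,b]$. Then $J(\nu)\subset[a-L,b+L]$, where $L=2\lceil\log_2p\rceil$.*

*Proof.* By (2.1), $\Delta\le X_{j+1}Y_j+X_jY_{j+1}\le2X_{j+1}Y_j$. The rectangle $|X|<X_{j+1}$, $|Y|<Y_j$ contains no non-zero lattice point, so Minkowski's theorem gives the upper bound. If $j$ is the last index, the same theorem applied to the strip $|Y|<Y_j$ gives $Y_j=0$, so $\omega$ is rational. Conversely, if $\omega$ is rational, some $Y_j$ vanishes and this $j$ is last.

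Choose signs so that $X(\nu_i)\ge0$. Among three consecutive indices there are $a<b$ with $Y(\nu_a)Y(\nu_b)\ge0$. Then $|Y(\nu_b-\nu_a)|\le Y_a$, and minimality gives $X_b-X_a\ge X_a$. Hence $X_{j+2}\ge2X_j$. The bound for $Y$ follows by reflection.

If $b+1\in\mathcal J$, then $\max J(\nu)\le b$ if and only if $|X(\nu)|<X_{b+1}$. So (ii) follows from $|X(\nu)|\le\Delta/(8Y_j)<X_{j+1}$, and (iii) from $pX_{b+1}\le X_{b+L+1}$, together with the analogous inequalities for $Y$. ∎

**Lemma 2.** *For every $J$,*
$$\sum_{\nu\in W,\ J(\nu)=J}\lambda(\nu)^{-2}\le C\varepsilon^2\,2^{-|J|/2}.$$

*Proof.* By Pick's formula, a rectangle $|X|\le x_0$, $|Y|\le y_0$ which contains two independent lattice vectors contains at most $Cx_0y_0/\Delta$ lattice points. Consider the vectors $\nu$ with $|X(\nu)|\ge x_0$ and $|Y(\nu)|\ge y_0$ such that the rectangle $|X|\le|X(\nu)|$, $|Y|\le|Y(\nu)|$ contains two independent lattice vectors. A dyadic decomposition in $|X|$ and $|Y|$ shows that the sum of $\lambda^{-2}$ over them is at most $C/(\Delta x_0y_0)$.

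If $J=[a,b]$ with $a<b$, take $(x_0,y_0)=(X_b,Y_a)$ and use (3.1).

Let $J=\{j\}$. If $\nu$ is not a multiple of $\nu_j$, then (2.1) gives
$$\max\{|X(\nu)|Y_j,\ |Y(\nu)|X_j\}\ge\Delta/2.\tag{3.2}$$
So $\nu$ is covered by $(x_0,y_0)=(\Delta/(2Y_j),Y_j)$ or by $(X_j,\Delta/(2X_j))$. Finally, if $\nu=l\nu_j\in W$, then $|\lambda(\nu)|\ge|l|\Delta/8$, and we sum over $l$. ∎

By (2.1), $X(\nu)/X(\nu_j)-Y(\nu)/Y(\nu_j)\in D_j\mathbb Z$. For $\tau\in D_j^{-1}\mathbb Z$ we can therefore define the translation $T_j^\tau$ of $\mathbb T^2$ which multiplies the mode $\nu$ by
$$e^{2\pi i\tau X(\nu)/X(\nu_j)}=e^{2\pi i\tau Y(\nu)/Y(\nu_j)}.\tag{3.3}$$
This factor differs from $1$ by at most $2\pi|\tau|\rho_j(\nu)$, where
$$\rho_j(\nu)=\min\{|X(\nu)|/X_j,\ |Y(\nu)|/Y_j\}.$$
If $D_j=\infty$, all real $\tau$ are allowed, and the quotient with vanishing denominator is dropped in both formulas.

Put $d_j(J)=|J|+\operatorname{dist}(j,J)$. At most $3d$ intervals have $d_j(J)=d$, and they satisfy $\beta_J\le2^{\alpha d}\beta_j$.

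**Lemma 3.** *(i) If $0\ne\nu\notin S_j$, then $\rho_j(\nu)\le C\varepsilon\,2^{-d_j(J(\nu))/4}|\lambda(\nu)|$.*

*(ii) If four vectors of $\bigcup_iS_i$ have sum zero, then for each $j$ those lying in $S_j$ have sum zero.*

*(iii) For each $\nu\neq0$ there is $j$ with $\operatorname{dist}(j,J(\nu))\le2$ such that the mean of (3.3) over the allowed $\tau\in[0,2]$ has modulus at most $1/2$.*

*Proof.* (i) Let $J(\nu)=[a,b]$. Then
$$\rho_j(\nu)\le\frac{|\lambda(\nu)|}{X_bY_j}\ \text{ if }b>j,\qquad \rho_j(\nu)\le\frac{|\lambda(\nu)|}{X_jY_a}\ \text{ if }a<j.\tag{3.4}$$
Since $\max\{b-j,j-a\}\ge(d_j(J(\nu))-1)/2$, the claim follows from (3.1), unless $J(\nu)=\{j\}$. In that case it follows from (3.2) or, for $\nu=l\nu_j$, from $|l|\le8|\lambda(\nu)|/\Delta$.

(ii) For $i\ne j$, (3.4) gives $\rho_j(\nu_i)\le2/D_i$, so $\rho_j\le1/4$ on $S_i$. We may assume that between one and three of the vectors lie in $S_j$. Their sum is $l\nu_j$ with $|l|\le3D_j/8$. The function $\nu\mapsto\operatorname{dist}(X(\nu)/X(\nu_j),D_j\mathbb Z)$ is even, subadditive, bounded by $\rho_j$, and equal to $|l|$ at $l\nu_j$. If $D_j=\infty$, then $\rho_j$ itself has these properties. Hence $|l|\le3/4$, and $l=0$.

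(iii) By symmetry assume $X(\nu)\ne0$. Let $j$ be the smallest index with $|X(\nu)|Y_j\le\Delta/2$. By (2.1) we have $X_j\neq0$, so $j$ is not the first index. Thus $|X(\nu)|>\Delta/(2Y_{j-1})\ge X_j/2$.

By Lemma 1(i), $j-2\le\max J(\nu)\le j+1$. Moreover $\rho=|X(\nu)|/X_j$ lies in $[1/2,D_j/2]$. Summing the geometric series, or integrating if $D_j=\infty$, bounds the mean by $1/(4\rho)\le1/2$. ∎

## 4. Multiscale decomposition: the renormalized nonlinearity

Fix an envelope. Call a real trigonometric polynomial $u$ of mean zero *controlled* if
$$\|u_J\|_\infty\le4\cdot2^{-|J|/8}\beta_J\quad\text{for all }J.$$
Controlled functions form a convex, translation invariant set. If $u$ satisfies (2.3), then $\theta u$ is controlled.

Let $\Pi_j$ be the projection on the frequencies $\mathbb Z\nu_j$, that is, the average over the circles $\nu_j\cdot(t,x)=\xi$. Define
$$\|u\|_*=\sum_{d\ge1}d^{1/2}\Big(\sum_{|J|=d}\|u_J\|_\infty^2\Big)^{1/2}.$$

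**Lemma 4.** *Let $u$ be a real trigonometric polynomial of mean zero. For all $j$ and all even $p$,*
$$\sup_\xi\Pi_j[u^p]\le\big(Cp^{3/4}\|u\|_*\big)^p .$$
*In particular $\|u\|_p\le C_p\|u\|_*$. If $u$ is controlled, then $\sup_\xi\Pi_j[e^{a|u|}]\le C_a$ for every $a>0$.*

*Proof.* Let $L$ be as in Lemma 1(iii), and fix $d$. We divide the intervals of length $d$ into at most $3(d+2L)$ classes. Each interval within distance $L$ of $j$ forms a class by itself. The others are classified by the side of $j$ on which they lie and by their left endpoint modulo $d+2L$.

Take $p$ frequencies from a class of the second kind, with sum in $\mathbb Z\nu_j$. Since $j\in J(l\nu_j)$ for $l\neq0$, Lemma 1(iii) forces the sum to vanish. Distinct intervals of the class are more than $2L$ apart. By the same lemma, the partial sums on the two sides of any gap vanish. So the frequencies belonging to each interval have sum zero.

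It follows that $\Pi_j[(\sum u_J)^p]$, with the sum over the class, equals the $p$-th moment of a sum of independent centred variables distributed as the $u_J$. By Hoeffding's inequality its $p$-th root is at most $C\sqrt p\,(\sum\|u_J\|_\infty^2)^{1/2}$. For the classes of the first kind this bound is trivial. Now sum over the classes by Cauchy–Schwarz, and then over $d$.

If $u$ is controlled, then $\|u\|_*\le C$, because $\sum_{|J|=d}\beta_J^2\le dB$. The last claim follows by expanding $\cosh(au)$. ∎

Let $R_I$ be the projection on the frequency $0$ and the frequencies with $J(\nu)\subset I$. The next lemma says that, once the mean is subtracted, the nonlinearity is cubic in the *local* size of $u$.

**Lemma 5.** *If $u$ is controlled and odd in $x$, then for all $I$*
$$\|R_I\,\mathcal N_f(u)\|_2\le C(|I|\beta_I)^3 .$$
*The same bound holds for $\mathcal N_0$ and $\mathcal N_g$.*

*Proof.* The functions $y^3$ and $g$ satisfy the hypotheses on $f$ with a larger constant, so we treat only $f$. Say that $h\in L^2$ has *order $k$ at $j$* if $\|R_Ih\|_2\le C(|I|\beta_I)^k$ for all $I\ni j$. Say that it has *order $k$* if this holds for all $j$. Controlled functions have order $1$.

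Let $u$ be any controlled function, and let $T=T_j^\tau$ with $0\le\tau\le2$. Suppose $J=[a,b]$ lies to the left of $j$. On the frequencies of $u_J$ we have $|X(\nu)|/X_j\le X_{b+1}/X_j\le C2^{-\operatorname{dist}(j,J)/2}$. To the right of $j$ the same holds with $Y$. Bernstein's inequality therefore gives, for every $J$,
$$\|(T-1)u_J\|_\infty\le C2^{-d/8+\alpha d}\beta_j,\qquad d=d_j(J).\tag{4.1}$$
In particular $\|(T-1)u\|_\infty\le C\beta_j$.

We claim that if $h$ has order $k\le2$ at $j$, then
$$\|R_I[h\,(T-1)u]\|_2\le C(|I|\beta_I)^k\beta_j\qquad(I\ni j).\tag{4.2}$$
By Lemma 1(iii), in $R_I[h\,(T-1)u_J]$ we may replace $h$ by $R_{I'}h$, where $I'$ is the $(d+2)$-neighbourhood of $I$. We have $|I'|\beta_{I'}\le Cd\,2^{\alpha d}|I|\beta_I$. By (4.1) the sum over $J$ converges, since $3\alpha<1/8$. This proves (4.2).

Let $I^+$ be the $2$-neighbourhood of $I$. If $\langle\Psi\rangle=0$, then Lemma 3(iii) and Plancherel's identity give
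$$\|R_I\Psi\|_2^2\le\sum_{j\in I^+}\ \sup_{0\le\tau\le2}\|R_{I^+}(T_j^\tau-1)\Psi\|_2^2 .$$
Combined with (4.2), this yields the following rule.

(R) *Suppose $\langle\Psi\rangle=0$ and, for all $j$ and $\tau$, $(T-1)\Psi=h\,(T-1)u$ with $h$ of order $k\le2$ at $j$, uniformly. Then $\Psi$ has order $k+1$.*

We apply (R) three times. The functions $u^\zeta=u+\zeta(T-1)u$, $0\le\zeta\le1$, are controlled.

First let $\Psi_1(u)=f''(u)-\langle f''(u)\rangle$. Then $h=\int_0^1f'''(u^\zeta)\,d\zeta$ has order $0$ by Lemma 4. So $\Psi_1(u)$ has order $1$ for every controlled $u$.

Next let $\Psi_2(u)=f'(u)-\langle f'(u)\rangle-\langle f''(u)\rangle u$. Then
$$h=\int_0^1\big[\Psi_1(u^\zeta)+\langle f''(u^\zeta)-f''(u)\rangle\big]d\zeta .$$
The average is $O(\beta_j)$, so $h$ has order $1$ at $j$. Hence $\Psi_2(u)$ has order $2$ for every controlled $u$.

Finally let $u$ be odd in $x$ and $\Psi=\mathcal N_f(u)$. Then $\langle\Psi\rangle=\langle f''(u)\rangle=0$, and
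$$h=\int_0^1\big[\Psi_2(u^\zeta)+\langle f''(u^\zeta)\rangle u^\zeta+\langle f'(u^\zeta)-f'(u)\rangle\big]d\zeta .$$
The second term has order $2$ at $j$, since $\langle f''(u^\zeta)\rangle=O(\beta_j)$. The third equals $\int_0^\zeta\langle\Psi_1(u^{\zeta'})(T-1)u\rangle\,d\zeta'$, which is $O(\beta_j^2)$ by (4.2) with $I=\{j\}$. So $\Psi$ has order $3$. ∎

## 5. Bounds for the P and Q equations

For an odd periodic function $\eta$ and numbers $\lambda$, $M$, put
$$\mu=M-3\langle\eta^2\rangle,\qquad F=\lambda\eta''+\mu\eta+\eta^3,\qquad H=\tfrac12\lambda\eta'^2+\tfrac12\mu\eta^2+\tfrac14\eta^4 .$$
The bounds below are uniform as $\lambda_j\to0$. This is what allows Liouville frequencies.

**Lemma 6.** *Let $u$ solve (2.2) and satisfy (2.3). Then*
$$\|\Lambda u_J\|_2\le C|J|^3\beta_J,\qquad \|w_J\|_\infty\le C\varepsilon\,2^{-|J|/8}\beta_J.\tag{5.1}$$
*Fix $j$, and write $\eta=\eta_j$, $\lambda=\lambda_j$, $\beta=\beta_j$. If $\lambda\le0$, then $\|\eta'\|_2\le C\varepsilon\beta$. If $\lambda>0$, then*
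$$\|F\|_2\le C\varepsilon\beta^3,\qquad \max H-\min H\le C\varepsilon\beta^2.\tag{5.2}$$

*Proof.* The first bound in (5.1) follows from (2.2) and Lemma 5. The second follows from the first by Lemma 2 and Cauchy–Schwarz.

Assume $\eta\neq0$ and write $D=D_j$. From $|\lambda|\|\eta''\|_2\le C\beta$ and $1/D\le\varepsilon|\lambda|$ we get
$$\|\eta'\|_2/D\le C\varepsilon\beta,\qquad \|\eta'\|_2^2/D\le C\varepsilon\beta^2.\tag{5.3}$$

*Step 1: the bound on $F$.* Let $\lambda>0$ and $v=\sum_i\theta_i\eta_i$. By Lemma 3(ii), three frequencies of $v$ with sum in $S_j$ either all lie in $S_j$, or two of them are opposite vectors of another line. Hence $Q_j\mathcal N_0(v)=Q_j\mathcal N_0(\theta_j\eta)$, and equation Q$_j$ gives
$$F=(1-Q_j)\eta^3-\theta_jQ_j\big[\mathcal N_0(v+\theta_Ww)-\mathcal N_0(v)\big]-\varepsilon\theta_jQ_j\mathcal N_f(\theta u).$$
The first term has norm at most $C\beta^2\|\eta'\|_2/D\le C\varepsilon\beta^3$. The last is $O(\varepsilon\beta^3)$ by Lemma 5.

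For the middle term, note that $v+\zeta w$ is controlled for $|\zeta|\le c/\varepsilon$, by (5.1). By Lemma 5, the cubic polynomial $\zeta\mapsto Q_j\mathcal N_0(v+\zeta w)$ is $O(\beta^3)$ in $L^2$ on this interval. So its derivative on $[0,1]$ is $O(\varepsilon\beta^3)$.

*Step 2: an equation with slowly varying coefficients.* Let $\lambda$ be arbitrary. The function $\tilde u=\theta u-\theta_j\eta_j$ is controlled, and odd under $(t,x)\to(-t,-x)$. Equation Q$_j$ reads $-\lambda\eta''=Q_j[G(\cdot,\eta)]$, where
$$G(\xi,y)=\theta_j\Pi_j[g(\theta_jy+\tilde u)](\xi)+\big(M-\theta_j^2\langle g'(\theta u)\rangle\big)y+(1-\theta_j^4)\big(y^3-3\langle\eta^2\rangle y\big).$$
We consider only $|y|\le\beta$. Lemma 4 gives $|G_y|\le C$. Since the odd moments of $\tilde u$ vanish, the $\xi$-average $\bar G$ satisfies
$$\bar G(0)=0,\qquad \bar G'(y)=\mu+3y^2+O(\varepsilon).$$

Let $\nabla=(T_j^\tau-1)/(2\pi\tau)$ with $\tau=1/D$; if $D=\infty$, take the limit $\tau\to0$. Since $\tilde u$ has no frequencies in $S_j$, Lemma 3(i) and (5.1) give
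$$\|\nabla\tilde u\|_2\le C\varepsilon\sum_J2^{-d_j(J)/4}|J|^3\beta_J\le C\varepsilon\beta .$$
For $i=0,1$ we have $|\nabla g^{(i)}(\theta_jy+\tilde u)|\le Ce^{|\tilde u|+|T_j^\tau\tilde u|}|\nabla\tilde u|$. Cauchy–Schwarz on each circle and Lemma 4 then give
$$\|\nabla G(\cdot,y)\|_2+\|\nabla G_y(\cdot,y)\|_2\le C\varepsilon\beta .$$

Fix a smooth even cutoff, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Let $V$ multiply $e^{il\xi}$ by its value at $l/D$. Thus $Vh(\xi)=\int_{\mathbb R}\mathsf k(\zeta)h(\xi-\zeta/D)\,d\zeta$ for a fixed Schwartz function $\mathsf k$. Put $\Gamma(\cdot,y)=VG(\cdot,y)$.

For $|l|\le D/2$, the operator $\nabla$ multiplies $e^{il\xi}$ by a number of modulus at least $2|l|/\pi$. So $\Gamma_\xi(\cdot,y)$ and $\Gamma_{\xi y}(\cdot,y)$ are $O(\varepsilon\beta)$ in $L^2$. Consequently
$$\big\|\sup_y|\Gamma_\xi|\big\|_2\le C\varepsilon\beta,\qquad \Gamma=\mu y+y^3+O(\varepsilon\beta),\qquad \tfrac15\le\Gamma_y\le C.\tag{5.4}$$
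With $\xi'=\xi-\zeta/D$, the difference $r_0=V[G(\cdot,\eta)]-\Gamma(\cdot,\eta)$ equals
$$r_0(\xi)=\int\mathsf k(\zeta)\big[G(\xi',\eta(\xi'))-G(\xi',\eta(\xi))\big]d\zeta.$$
Since $Q_j=Q_jV$, we obtain
$$-\lambda\eta''=Q_j[\Gamma(\cdot,\eta)+r_0],\qquad \|r_0\|_2\le C\|\eta'\|_2/D.\tag{5.5}$$

*Step 3: the case $\lambda\le0$.* Testing (5.5) with $-\eta''$ gives
$$|\lambda|\|\eta''\|_2^2+\langle\Gamma_y\eta'^2\rangle=-\langle\Gamma_\xi\eta'\rangle+\langle r_0\eta''\rangle\le C\varepsilon\beta\|\eta'\|_2+C\varepsilon|\lambda|\|\eta''\|_2^2 .$$
By (5.4), $\|\eta'\|_2\le C\varepsilon\beta$.

*Step 4: the energy.* Let $\lambda>0$. The function $\Gamma(\xi,\eta(\xi))$ is odd, and its derivative has norm at most $C(\|\eta'\|_2+\beta)$. So (5.5) gives
$$\lambda\eta''+\Gamma(\cdot,\eta)=r,\qquad \|r\|_2\le C(\|\eta'\|_2+\beta)/D.$$
The function $\tilde H=\frac12\lambda\eta'^2+\int_0^\eta\Gamma\,dy$ has derivative $r\eta'+\int_0^\eta\Gamma_\xi\,dy$. This is $O(\varepsilon\beta^2)$ in $L^1$, by (5.3) and (5.4). Finally $|\tilde H-H|\le C\varepsilon\beta^2$, by (5.4). ∎

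*Proof of Proposition 1.* For each $J$ the functions $w^{(n)}_J$ are precompact in the uniform norm, by (5.1) and Lemma 2. So are the $\eta_j^{(n)}$ for each $j$: either $S_j$ is finite, or $\lambda_j=0$ and they are bounded in $H^1$. Pass to a subsequence along which every $u^{(n)}_J$ converges uniformly. If $\omega$ is rational there are finitely many $J$, so $u^{(n)}$ converges uniformly.

In general, the common envelope and dominated convergence show that the subsequence is Cauchy for $\|\cdot\|_*$. By Lemma 4 it converges in every $L^p$ to a function $u$ with $e^{c|u|}\in L^1$ for all $c$. Since $\beta_{i_n}\to0$, the functions $\theta u^{(n)}$ have the same limit. The exponential bounds give $g(\theta u^{(n)})\to g(u)$ in $L^2$.

Fix $\nu\neq0$. For large $n$, equation (2.2) with $s=0$ says that $\Lambda u^{(n)}$ and $g(\theta u^{(n)})$ have the same $\nu$-th Fourier coefficient. For $\nu=0$ both coefficients vanish by oddness. Hence $\Lambda u=g(u)$. ∎

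We also need the relation between amplitude and number of zeros on a line. For $b\ge0$ define
$$\varrho_b(\phi)=(1+b+b\sin^2\phi)^{-1/2},\qquad \kappa_b=\frac{\langle\varrho_b\sin^2\phi\rangle}{\langle\varrho_b\rangle},$$
$$\mathcal M(b)=\langle\varrho_b\rangle^2(1+6b\kappa_b),\qquad \mathcal P(b)=\frac{6b\kappa_b}{1+6b\kappa_b}.$$
In Appendix A1 we show that $\mathcal M'>0$ and $\mathcal P'>0$. Define $b_0$ by $\mathcal P(b_0)=1/2$, and set $M_0=\mathcal M(b_0)\in(1,2)$. From now on
$$\gamma=\varepsilon^{2/3}.$$
The following result is proved in Appendix A2.

**Lemma 7.** *Let $\lambda>0$, $M\in[\frac12,2]$ and $0<\beta\le\sqrt B$. Let $\eta$ be smooth, odd and $2\pi$-periodic, with $\|\eta\|_\infty\le\beta$ and $\mu\ge1/4$, and assume (5.2). Put $z=\sqrt\lambda\,\eta'(0)$. Then*
$$\|\eta\|_\infty^2\le4z^2+C\varepsilon\beta^2.\tag{5.6}$$
*If $z^2\ge\gamma\beta^2$, the zeros of $\eta$ are simple. Let $2k$ be their number in $[0,2\pi)$, and define $b>0$ by $z^2=2\mu^2b(1+b)$. Then $b\le4$ and*
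$$\lambda k^2=M/\mathcal M(b)+O(\gamma\beta^2),\qquad 3\langle\eta^2\rangle=M\mathcal P(b)+O(\gamma\beta^2).\tag{5.7}$$
*Moreover $E=M-\lambda k^2$ satisfies*
$$K^{-1}z^2-C_1\gamma\beta^2\le E\le K\min\{z^2,\langle\eta^2\rangle\}+C_1\gamma\beta^2.\tag{5.8}$$
*Here $K\ge1$ is an absolute constant, independent of $B$ and of the constant in (5.2).*

## 6. Removal of the counterterm

We use the Brouwer degree [11]. Call a set $Z$ of solutions *isolated* if it is compact and open in the set of all solutions. Its degree $\deg Z$ is the degree on a small neighbourhood. It is additive, multiplicative on products, and invariant under linear conjugation. It is constant along a path of systems if the union of the sets $Z$ is isolated among the solutions of the whole path. By Borsuk's theorem, it is odd if the map is odd and $0\in Z=-Z$.

Fix $B=32K\sum_{i\in\mathbb Z}4^{-\alpha|i|}$. Call $j\ge1$ *oscillatory* if $\lambda_j>0$ and $S_j\neq\emptyset$. For such $j$ put $z_j=\sqrt{\lambda_j}\,\eta_j'(0)$ and $E_{j,k}=M-\lambda_jk^2$. A *label* is a triple $(j,k,\pm)$ with $j$ oscillatory and $k\ge1$.

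Let $A$ be a set of labels with distinct $j$, containing $(1,1,+)$, and let $A^*=A\setminus\{(1,1,+)\}$. The set $A$ lists the branches being followed. Define
$$\beta_i^2=8K\sup_{(j,k,\pm)\in A}4^{-\alpha||i|-j|}E_{j,k},\qquad \delta_i=(3K+C_1)\gamma\beta_i^2 .\tag{6.1}$$
For fixed $A$, the function $M\mapsto\beta_i^2$ is increasing, with Lipschitz constant $8K$. So every $E_{j,k}-\delta_j$ is strictly increasing in $M$.

**Definition 4.** *The pair $(M,A)$ is admissible if*
$$|M-M_0|\le\sqrt\gamma,\qquad \sum_AE_{j,k}\le2,\qquad \delta_j\le E_{j,k}\le M-1\ \text{ on }A.$$
*Suppose also that the lines occurring in $A$ lie in $\Omega_N$. Call the other oscillatory lines in $\Omega_N$ free. A state $\mathfrak s$ of level $N$ over $(M,A)$ is a choice, for each free line, of an integer $k_j\ge0$ with*
$$E_{j,k_j+1}\le\delta_j\le E_{j,k_j}.$$

Such integers exist because $E_{j,0}=M\ge\delta_j$. By the choice of $B$, (6.1) is an envelope for every admissible pair.

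**Definition 5.** *A solution carries the label $(j,k,\pm)$ if $\pm z_j\ge\sqrt{2\gamma}\,\beta_j$ and $\eta_j$ has $2k$ zeros. We denote by $Z(\mathfrak s,\theta)$ the set of solutions of (2.2) which satisfy (2.3), carry all labels of $A$, and carry no label $(j,k,\pm)$ with $j$ free and $k\le k_j$.*

Put $\psi(M)=M\big(2\mathcal P(\mathcal M^{-1}(M))-1\big)$. Then $\psi(M_0)=0$ and $\psi'(M_0)>0$.

**Lemma 8.** *(i) The set $Z(\mathfrak s,\theta)$ is isolated. So is the union of these sets when $\theta$ varies and $M$ runs over a compact interval on which $A$ and the $k_j$ define a state.*

*(ii) On $Z(\mathfrak s,1)$ one has $s\le-\psi(M)-c\sum_{A^*}E_{j,k}+C\gamma$. If $A^*=\emptyset$, then $s=-\psi(M)+O(\gamma)$.*

*(iii) If $|M-M_0|+\sum_{A^*}E_{j,k}=O(\gamma)$, then $\|u-u_0\|_p\le C_p\varepsilon^{1/3}$ on $Z(\mathfrak s,\theta)$.*

*Proof.* Let $u\in Z(\mathfrak s,\theta)$. On a free line, either $z_j^2<2\gamma\beta_j^2$, or $u$ carries a label with $E_{j,k}\le\delta_j$. So Lemmas 6 and 7 give, for $j\geq1$,
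$$\|\eta_j\|_\infty^2\le\begin{cases}4KE_{j,k}+C\gamma\beta_j^2&\text{if }(j,k,\pm)\in A,\\ C\gamma\beta_j^2&\text{if $j$ does not occur in }A.\end{cases}\tag{6.2}$$

(i) The solutions satisfying (2.3) form a compact set. Consider a label with $E_{j,k}\ge\delta_j$. If $z_j^2\ge\gamma\beta_j^2$ and $\eta_j$ has $2k$ zeros, then these zeros are simple, and $z_j^2\ge3\gamma\beta_j^2$ by (5.8). So carrying this label is a locally constant property on that compact set. All labels in Definition 5 are of this kind.

It remains to show that the inequalities (2.3) are strict on $Z(\mathfrak s,\theta)$. For $w$ this is (5.1). For $\eta_j$ it follows from (6.2), since $8KE_{j,k}\le\beta_j^2$ on $A$. If $j$ does not occur in $A$, then $\mu_j=M-O(\gamma)$. If it does, then $\lambda_jk^2\ge1$, so (5.7) gives $b\le b_0+O(\sqrt\gamma)$ and $\mu_j\ge M/2-O(\sqrt\gamma)>1/4$.

(ii) We have $s=M-6\sum_{j\ge1}\langle\eta_j^2\rangle+O(\varepsilon)$. By (5.7), $M-6\langle\eta_1^2\rangle=-\psi(M)+O(\gamma)$. By (6.2), the lines not in $A$ contribute $O(\gamma)$ in total. For the lines in $A^*$ use (5.8).

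(iii) By (5.1) and (6.2), the part of $u$ outside the lines $\pm1$ has $\|\cdot\|_*$-norm $O(\sqrt\gamma)$, and Lemma 4 applies. On line $1$, (5.7) gives $b=b_0+O(\gamma)$ and $\mu_1=M_0/2+O(\gamma)$. By Appendix A1, $z_1=\dot a_0(0)+O(\gamma)$. Since $\|F\|_2\le C\varepsilon$, Gronwall's inequality gives $\|\eta_1-a_0\|_\infty\le C\gamma$. ∎

Put $A_0=\{(1,1,+)\}$. By (ii) we can fix $M_-=M_0-C_2\gamma$ so that $s>0$ on $Z(\mathfrak s,1)$ for all states over $(M_-,A_0)$. Again by (ii), if $M\ge M_-$ and $s\ge0$ somewhere on $Z(\mathfrak s,1)$, then
$$|M-M_0|+\sum_{A^*}E_{j,k}\le C_3\gamma.\tag{6.3}$$
When $s$ has no zero on $Z(\mathfrak s,1)$, define
$$\chi(\mathfrak s)=\deg\{u\in Z(\mathfrak s,1):s>0\}\pmod 2.$$

**Lemma 9.** *Every state over $(M_-,A_0)$ has $\chi=1$.*

*Proof.* By Lemma 8(i) it is enough to show that $\deg Z(\mathfrak s,0)$ is odd. For $\theta=0$ the system splits into the invertible equation $(\Lambda-M)w=0$ and the odd equations
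$$(\Lambda-M)\eta_j=Q_j\mathcal N_0(\eta_j),\qquad j\ge1.$$
Accordingly $Z(\mathfrak s,0)=\{0\}\times\prod_jZ_j$. For $j\ge2$ we have $0\in Z_j=-Z_j$. We show that $Z_1$ is isolated and of degree one. Then all the factors are non-empty, hence isolated, and Borsuk's theorem finishes the proof.

Keep $\beta_1^2=8K(M_--1)$ fixed. Consider the equation for $\eta=\eta_1$, with $\frac12\le M\le M_-$, in the region $\|\eta\|_\infty\le\beta_1$, $\mu\ge1/4$. For a solution we have $F=(1-Q_1)\eta^3$, $H'=F\eta'$ and $\|\eta'\|_2\le C\|\eta\|_\infty$. So a non-zero solution satisfies (5.2) with $\beta=\|\eta\|_\infty$.

Lemma 7 gives $z^2\ge\beta^2/5$, and then $M-k^2\ge\beta^2/(6K)$. Hence $k=1$, $M>1$ and $\beta<\beta_1$. As in Lemma 8, $\mu>1/4$. There are thus no solutions on the boundary of the region. The total degree is $1$, because for $M=1/2$ the only solution is $0$, of index $1$.

For $M=M_-$ the zero solution has index $-1$. By (5.8) the other solutions have $z^2\ge c$, so they form the disjoint isolated sets $Z_1$ and $-Z_1$. These have the same degree. Therefore $1=-1+2\deg Z_1$. ∎

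Call an admissible pair $(M,A)$ *good* if $M\ge M_-$, $A$ is finite, and for infinitely many $N$ some state of level $N$ over it has $\chi=1$. Good pairs satisfy (6.3). By Lemma 9, $(M_-,A_0)$ is good.

Call *approximate solution* any element with $s=0$ of a set $Z(\mathfrak s,\theta)$ over a pair satisfying (6.3). By Lemma 8(iii), Proposition 2 follows once we find an approximating sequence made of approximate solutions.

**Lemma 10.** *Suppose that no such sequence exists, and let $(M,A)$ be good. Then there is a good pair $(M',A')$ with $M'\ge M$, where $A'$ is $A$ together with one label on a new line $i$. Moreover there are approximate solutions of arbitrarily high level, with the envelope of $(M',A')$, whose couplings other than $\theta_{\pm i}$ equal $1$.*

*Proof.* Let $M^*\le M_0+\sqrt\gamma$ be the largest value at which $\sum_AE_{j,k}\le3/2$. By (6.3), $M<M^*$. The pair stays admissible when $M$ is increased up to $M^*$, and (6.3) fails at $M^*$.

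Take a state of level $N$ over $(M,A)$ with $\chi=1$, and increase $M$ to $M^*$. Whenever a free line $i$ reaches $E_{i,k_i+1}=\delta_i$, replace $k_i$ by $k=k_i+1$. Call this a *switch*. Simultaneous switches are performed one after another. There are finitely many switches, and we have a state at all times.

Consider a switch at the value $M'$, and put $A_\pm=A\cup\{(i,k,\pm)\}$. Since $8KE_{i,k}=8K\delta_i\le\beta_i^2$, adding the label does not change the envelope (6.1). So $(M',A_\pm)$ are admissible, and the remaining $k_j$ define states $\mathfrak s_\pm$ over them. By Definition 5,
$$Z(\mathfrak s_{\rm before},1)=Z(\mathfrak s_{\rm after},1)\sqcup Z(\mathfrak s_+,1)\sqcup Z(\mathfrak s_-,1).\tag{6.4}$$

All the states met in this way, including the $\mathfrak s_\pm$, have envelopes bounded by that of $(M^*,A)$. If for infinitely many $N$ one of their sets $Z(\cdot,1)$ contained a zero of $s$, we would have a sequence of the excluded kind. So for large $N$ the number $\chi$ is defined for all of them.

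By Lemma 8(i), $\chi$ is constant between switches. It equals $1$ at the start. It equals $0$ at $M^*$, where (6.3) fails. By (6.4) there is therefore a switch with
$$\chi(\mathfrak s_+)\ne\chi(\mathfrak s_-).\tag{6.5}$$
One of these two numbers is $1$, so both pairs $(M',A_\pm)$ satisfy (6.3).

At this switch, lower $\theta_{\pm i}$ from $1$ to $0$. At the end, $\eta_i$ appears only in its own equation, which is odd, and it does not appear in $s$. The reflection $\eta_i\to-\eta_i$ is then a symmetry of the system which preserves $s$ and exchanges $Z(\mathfrak s_+,\theta)$ and $Z(\mathfrak s_-,\theta)$. If $s$ had no zero on these sets during the deformation, (6.5) would be false. So there is an approximate solution of level $N$ whose couplings other than $\theta_{\pm i}$ equal $1$.

The index $i=i(N)$ is bounded, since otherwise these solutions would contain a sequence of the excluded kind. As $\lambda_ik^2\le2$, only finitely many labels can occur. Hence the same label gives $\chi=1$ in (6.5) for infinitely many $N$. The value $M'$ is determined by $A$ and this label, through the equation $E_{i,k}=\delta_i$. This gives the good pair $(M',A')$. ∎

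*Proof of Proposition 2.* Suppose that there is no approximating sequence of approximate solutions. Starting from $(M_-,A_0)$ and applying Lemma 10 repeatedly, we obtain good pairs $(M_n,A_n)$, $n\ge1$, with $M_n\uparrow M_\infty$ and $A_n\uparrow A_\infty$. The added lines $i_n$ are distinct, so $i_n\to\infty$.

Each $E_{j,k}$ is positive from the moment its label is added, and increases with $M$. By monotone convergence,
$$\sum_{A_\infty}(M_\infty-\lambda_jk^2)=\lim_{n\to\infty}\sum_{A_n}(M_n-\lambda_jk^2)\le2 .$$
Thus (6.1), evaluated at $(M_\infty,A_\infty)$, is an envelope, and it dominates the envelopes of all the $(M_n,A_n)$.

For each $n$, Lemma 10 provides an approximate solution of level at least $n$ whose couplings other than $\theta_{\pm i_n}$ equal $1$. These form an approximating sequence, a contradiction. ∎

## 7. Higher frequencies and arbitrary periods

*Proof of the Theorem.* Put $a=q\sqrt{\varepsilon/|\Phi|}$ and $u(x,t)=aU(qx,q\omega_\varepsilon t)$. Then $u$ solves (1.1) provided that
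$$\Lambda U=g(U),\qquad g(y)=\varphi(ay)/(\Phi a^3).\tag{7.1}$$
For $q^2\varepsilon$ small, (1.2) gives $|g'''(y)-6|\le Cq^2\varepsilon\,e^{|y|}$. Also $g(0)=g'(0)=g''(0)=0$. So (1.5) and (1.6) hold with $q^2\varepsilon$ in place of $\varepsilon$, and with $C_0$ depending only on $\varphi$.

Propositions 1 and 2 give a solution with $\|U-u_0\|_p\le C_p(q^2\varepsilon)^{1/3}$, continuous if $\omega_\varepsilon$ is rational. This is (1.4). Since $a_0>0$ on $(0,\pi)$, the Fourier coefficient of $u_0$ at $(1,1)$ is non-zero. The same is true of $U$ if $\varepsilon_0$ is small, so $U$ has minimal period $2\pi$ in time. ∎

*Proof of the Corollary.* For $\varphi(u)=\Phi u^3-m_0u$, formula (7.1) gives
$$g(y)=y^3+\varepsilon f(y),\qquad f(y)=-\frac{\sigma m_0}{q^2\varepsilon^2}\,y.$$
Fix a small $\varepsilon_1$, and let $\varepsilon\in[\varepsilon_1/2,\varepsilon_1]$ and $q^2\ge4|m_0|/\varepsilon_1^2$. Then (1.6) holds with $C_0=1$. As above, we obtain a solution of minimal period $2\pi/(q\omega_\varepsilon)$ with $\|u\|_2$ comparable to $q$.

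Since $\omega_\varepsilon$ runs over an interval, the frequencies $q\omega_\varepsilon$ cover a half-line. This proves the first statement. The second follows by applying the first to $T/l$ for all large integers $l$. ∎

## Appendix A1. The solution of (1.3)

We have $-1/(1+2b)\le\partial_b\log\varrho_b\le0$. Also $\min\varrho_b/\max\varrho_b\ge1/\sqrt2$, so $\kappa_b\ge1/(2\sqrt2)>1/3$. Writing $\mathcal M=\langle\varrho_b\rangle\langle(1+6b\sin^2\phi)\varrho_b\rangle$, we find
$$(\log\mathcal M)'\ge\frac{6\kappa_b}{1+6b\kappa_b}-\frac2{1+2b}=\frac{6\kappa_b-2}{(1+6b\kappa_b)(1+2b)}>0,$$
$$(b\kappa_b)'\ge\kappa_b\Big(1-\frac b{1+2b}\Big)>0 .$$
So $\mathcal M'>0$ and $\mathcal P'>0$, and $b_0$ is well defined. Moreover $1=\mathcal M(0)<M_0=2\langle\varrho_{b_0}\rangle^2<2$.

For $\mu>0$, the odd solutions of $\ddot a+\mu a+a^3=0$ with $\dot a(0)>0$ are
$$a=\sqrt{2\mu b}\,\sin\phi,\qquad \varrho_b(\phi)\,\dot\phi=\sqrt\mu,\qquad\phi(0)=0,$$
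with $b>0$. Their minimal period is $2\pi\langle\varrho_b\rangle/\sqrt\mu$, and they satisfy $3\langle a^2\rangle=6\mu b\kappa_b$ and $\dot a(0)^2=2\mu^2b(1+b)$. Such a function solves (1.3) with minimal period $2\pi$ exactly when $b=b_0$ and $\mu=M_0/2$. This determines $a_0$.

## Appendix A2. Proof of Lemma 7

Since $\eta(0)=0$, (5.2) gives $H=z^2/2+O(\varepsilon\beta^2)$. Together with $\eta^2\le8H$, this proves (5.6).

Let $z^2\ge\gamma\beta^2$. Then $H\ge z^2/4$ everywhere, so the zeros of $\eta$ are simple. Put $p=\sqrt\lambda\,\eta'$, and define $a>0$ and an angle $\phi$, as functions of $(\eta,p)$, by
$$H=\tfrac12\mu a^2+\tfrac14a^4,\qquad \eta=a\sin\phi,\qquad p=a\cos\phi\,\sqrt{\mu+\tfrac12(a^2+\eta^2)} .$$
Along the solution, $a^2=2\mu b+O(\varepsilon\beta^2)$. At a maximum of $|\eta|$ we have $a\le\beta$, so $c|z|\le a\le C$ everywhere. The function $a^2$ is smooth in $(\eta,p)$, and therefore $|\partial_p\phi|\le C/a$.

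From $\sqrt\lambda\,\eta'=p$ and $\sqrt\lambda\,p'=-\mu\eta-\eta^3+F$ we obtain
$$\sqrt\lambda\,\phi'=\sqrt{\mu+\tfrac12a^2(1+\sin^2\phi)}+F\,\partial_p\phi .$$
Hence
$$\sqrt{\lambda/\mu}\;\varrho_b(\phi)\,\phi'=1+O\big(\varepsilon\beta^2+|F|/|z|\big).\tag{A2.1}$$
By (5.2) and $\varepsilon/\sqrt\gamma=\gamma$, the error is $O(\gamma\beta^2)$ in $L^1$.

At the zeros of $\eta$ we have $\partial_p\phi=0$, and so $\phi'>0$. Thus $\phi$ increases by $2\pi k$ over a period. Average (A2.1) in $\xi$, first as it stands and then multiplied by $\sin^2\phi$. This gives
$$k\sqrt{\lambda/\mu}\,\langle\varrho_b\rangle=1+O(\gamma\beta^2),\qquad \langle\sin^2\phi(\xi)\rangle=\kappa_b+O(\gamma\beta^2).$$
Consequently
$$3\langle\eta^2\rangle=6\mu b\kappa_b+O(\gamma\beta^2),\qquad M=\mu(1+6b\kappa_b)+O(\gamma\beta^2),$$
and (5.7) follows. Since $M\le2$, $\mu\ge1/4$ and $\kappa_b>1/3$, we also get $b\le4$.

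On $[0,4]$ the functions $1-1/\mathcal M(b)$, $\mathcal P(b)$ and $b(1+b)$ are comparable to $b$, with absolute constants, by Appendix A1. This proves (5.8). ∎
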